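\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmBM}{Theorem BM}
\newtheorem*{thmB}{Theorem B}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\Mad}{\mathbf{Mad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{Multiplicatively badly approximable numbers\\ on an arbitrary fibre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha$ be any real number and $f$ any positive non-decreasing function. We prove that the set of real numbers $\beta$ with
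$$\liminf_{q\to+\infty}\, q\cdot f(q)\cdot\|q\alpha\|\cdot\|q\beta\|>0$$
has full Hausdorff dimension if, and only if, both $q f(q)\|q\alpha\|$ and $f(q)/\log q$ are bounded away from zero. Countably many numbers $\alpha$, and the corresponding linear forms, can be treated at the same time. The proof combines a Cantor construction with the spectral gap for two actions of $\SL_2(\R)$.
\end{abstract}

\section{Introduction}

Write $\|\cdot\|$ for the distance to the nearest integer. The Littlewood conjecture, which is still open, predicts that
\begin{equation}\label{LC}
\liminf_{q\to+\infty}\, q\cdot\|q\alpha\|\cdot\|q\beta\|=0
\end{equation}
for all real numbers $\alpha,\beta$. Einsiedler, Katok and Lindenstrauss \cite{EKL} showed that the possible exceptions form a set of Hausdorff dimension zero. By a theorem of Gallagher \cite{Gal}, for almost every pair \eqref{LC} remains true with an extra factor $(\log q)^2$. We are interested in how large an extra factor must be for \eqref{LC} to fail often. For a real number $\alpha$ and a function $f$, put
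$$\Mad_\alpha(f)=\Bigl\{\beta\in\R:\ \liminf_{q\to+\infty}\, q\cdot f(q)\cdot\|q\alpha\|\cdot\|q\beta\|>0\Bigr\},$$
and let $\Bad$ be the set of $\alpha$ with $\inf_{q\ge1}q\|q\alpha\|>0$. Using the method of Peres and Schlag \cite{PS}, Bugeaud and Moshchevitin \cite{BM} obtained the following result.

\begin{thmBM}
If $\alpha\in\Bad$ and $f(q)=(\log q)^2$, then $\Mad_\alpha(f)$ has full Hausdorff dimension.
\end{thmBM}

Badziahin and Velani \cite{BV} conjectured that, for $f(q)=(\log q)^\lambda$, the pairs $(\alpha,\beta)$ with $\beta\in\Mad_\alpha(f)$ form a set of dimension $2$ if $\lambda\ge1$, and that there are no such pairs if $\lambda<1$. The closest result in the literature is due to Badziahin \cite{Ba}.

\begin{thmB}
If $\alpha\in\Bad$ and $f(q)=\log q\cdot\log\log q$, then $\Mad_\alpha(f)$ has full Hausdorff dimension.
\end{thmB}

Badziahin also treats the linear form $x\alpha+y\beta$. Fregoli and Kleinbock \cite{FK} extended his work to higher dimensions, and they point out that their argument only needs $q\|q\alpha\|\gg1/\log\log q$. This is still a null set of fibres. By contrast, Gallagher's theorem has been studied on very general fibres, including Liouville ones; see \cite{BHV,CT}.

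In this paper we remove the hypothesis on $\alpha$ and the factor $\log\log q$, and we show that nothing more can be removed: we determine all pairs $(\alpha,f)$, with $f$ non-decreasing, for which $\Mad_\alpha(f)$ has full dimension. Section 2 contains the statements and Section 3 the auxiliary lemmas. The proofs occupy Sections 4 and 5, and Section 6 adds some complements.

We write $\mes$ for Lebesgue measure. The symbol $|\cdot|$ denotes the length of an interval, the Euclidean norm of a vector, or the operator norm of a matrix. In the proofs, the constants implied by $\ll$ are absolute unless otherwise indicated.

\section{Main results}

Our first theorem imposes no Diophantine condition on $\alpha$ and no regularity condition on $f$ other than monotonicity.

\begin{theorem}\label{T1}
Let $\alpha$ be a real number and let $f:\Z_{\ge1}\to\R_{>0}$ be non-decreasing. The set $\Mad_\alpha(f)$ has full Hausdorff dimension if, and only if,
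\begin{equation}\label{c1}
\liminf_{q\to+\infty}\, q\cdot f(q)\cdot\|q\alpha\|>0
\end{equation}
and
\begin{equation}\label{c2}
\liminf_{q\to+\infty}\, f(q)/\log q>0 .
\end{equation}
If \eqref{c1} fails, this set is empty. If \eqref{c2} fails, its dimension is at most $45/46$.
\end{theorem}

Thus, from the factor $\log q$ on, the only obstruction is the trivial one.

\begin{corollary}\label{C1}
Let $\lambda\ge1$ and let $\alpha$ be a real number. There exists $\beta$ with
$$\liminf_{q\to+\infty}\, q\cdot(\log q)^\lambda\cdot\|q\alpha\|\cdot\|q\beta\|>0$$
if, and only if, $\liminf_{q\to+\infty} q(\log q)^\lambda\|q\alpha\|>0$. In this case the set of such $\beta$ has full Hausdorff dimension.
\end{corollary}

For $\lambda=1$ this applies to every $\alpha$ in $\Bad$ and also, for instance, to $\alpha=e$, whose $i$-th partial quotient is $O(i)$. For $\lambda>1$ it applies to almost every $\alpha$.

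For irrational $\alpha$ and $Q\ge1$, set
$$M(Q)=M_\alpha(Q)=\max_{1\le q\le Q}\frac1{q\|q\alpha\|},\qquad f_\alpha(q)=\log q+M_\alpha(q).$$
For non-decreasing $f$, conditions \eqref{c1} and \eqref{c2} together say that $f/f_\alpha$ is bounded away from zero. So $f_\alpha$ is the critical function of the fibre over $\alpha$.

At the critical function we prove more than full dimension. A \emph{dyadic interval of level $n\ge0$} is an interval $[a2^{-n},(a+1)2^{-n})$ with $a\in\Z$. Let $0<\sigma<1$. For $E\subset\R$, let $\mathcal H^\sigma_\infty(E)$ be the infimum of $\sum|J|^\sigma$ over the countable coverings of $E$ by intervals $J$ of positive length, and put
$$w_n(E)=\sup_I\,|I|^{-\sigma}\,\mathcal H^\sigma_\infty(E\cap I),$$
where $I$ runs through the dyadic intervals of level $n$. We call $E$ \emph{$\sigma$-thin} if, for every $\eps>0$, it can be covered by sets $E_0,E_1,\dots$ with $w_n(E_n)\le\eps$ for all $n$. Since $w_n$ is countably subadditive, a countable union of $\sigma$-thin sets is $\sigma$-thin. Countable sets are $\sigma$-thin, and the complement of a $\sigma$-thin set has dimension $1$ in every open interval (Lemma \ref{Lthin}). The notion is modelled on the Cantor winning and potential winning sets of \cite{BH,BHNS}.

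\begin{theorem}\label{T2}
There is an absolute constant $\sigma<1$ with the following property. For every irrational $\alpha$, all real numbers $\beta$ outside a $\sigma$-thin set belong to $\Bad$ and satisfy both
\begin{equation}\label{sim}
\inf_{q\ge1}\ q\cdot f_\alpha(q)\cdot\|q\alpha\|\cdot\|q\beta\|>0
\end{equation}
and
\begin{equation}\label{dual}
\inf_{(x,y)\in\Z^2\setminus\{(0,0)\}}\ \Pi\cdot f_\alpha(\Pi)\cdot\|x\alpha+y\beta\|>0,
\end{equation}
where $\Pi=\max\{1,|x|\}\cdot\max\{1,|y|\}$.
\end{theorem}

\begin{corollary}\label{C2}
Let $\mathcal S$ be a countable set of irrational numbers. The set of $\beta\in\Bad$ satisfying \eqref{sim} and \eqref{dual} for every $\alpha\in\mathcal S$ has Hausdorff dimension $1$ in every non-empty open interval.
\end{corollary}

Restricting to $\alpha\in\Bad$ gives, in particular, the case $\lambda\ge1$ of the conjecture of Badziahin and Velani.

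\begin{corollary}\label{C3}
The set of pairs $(\alpha,\beta)\in\Bad\times\Bad$ such that
$$\liminf_{q\to+\infty}\, q\cdot\log q\cdot\|q\alpha\|\cdot\|q\beta\|>0\quad\text{and}\quad
\liminf_{\Pi\to+\infty}\,\Pi\cdot\log\Pi\cdot\|x\alpha+y\beta\|>0$$
has Hausdorff dimension $2$.
\end{corollary}

Let us describe the method. As in \cite{FK}, we express the problem in terms of lattices in $\R^3$. At a given scale in $\beta$ there are about $\log q$ conditions, each excluding a proportion about $c/\log q$. We group them into blocks and regard a whole block as one set of small measure in the space of lattices. Passing to a subinterval amounts to acting by an element of $\SL_2(\R)$, and this action has a spectral gap, however complicated the set may be. We declare an interval dangerous if it is excluded, or if too many of its subintervals are dangerous. This is a bootstrap percolation (see \cite{CFKR} for this process on expander graphs), and the spectral gap keeps it from spreading. It then remains to compare the fibre over $\alpha$ with an invariant measure, and crude upper bounds suffice for that. The two homogeneous spaces that we use also occur in the work of Chow and Yang \cite{CY} on equidistribution of lines.

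\section{Auxiliary results}

From now on $\alpha$ is irrational. When $R=2^\ell$ is given, the \emph{children} of a dyadic interval of level $n$ are its $R$ dyadic subintervals of level $n+\ell$. The first lemma is the usual potential argument (compare \cite{BHNS}).

\begin{lemma}\label{Lthin}
The complement of a $\sigma$-thin set $E$ has Hausdorff dimension $1$ in every dyadic interval $I_0$.
\end{lemma}

\begin{proof}
Take $R=2^\ell$ with $4R^\sigma\le R/2$, and take a covering $(E_n)$ of $E$ corresponding to some $\eps$ with $2R\eps\le R^{-\sigma}$. For each dyadic interval $I$, of level $n$ say, cover $E_n\cap I$ by a family $\mathcal F(I)$ of subintervals of $I$ with $\sum|J|^\sigma\le2\eps|I|^\sigma$. Put
$$\Phi(I)=\sum_{I'\supsetneq I}\ \sum_{J\in\mathcal F(I'),\ J\cap I\ne\emptyset}(|J|/|I|)^\sigma ,$$
and call $I$ good if $\Phi(I)\le R^{-\sigma}$. If $\eps$ is small enough, $I_0$ is good.

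Let $I$ be good. An interval $J$ counted for a child of $I$ is either counted in $\Phi(I)$, or belongs to $\mathcal F(I')$ for one of the $R-1$ dyadic intervals $I'\subset I$ with $|I'|>|I|/R$. Each kind contributes at most $R^{-\sigma}$ to $\sum(|J|/|I|)^\sigma$. In particular $|J|\le|I|/R$, so $J$ meets at most two children. The sum of $\Phi$ over the children is therefore at most $4$, and at least $R-4R^\sigma\ge R/2$ children are good.

Keeping $R/2$ good children at each step, we get a Cantor set of dimension at least $1-1/\ell$, by the mass distribution principle. Each of its points, dyadic rationals excepted, lies in arbitrarily short good intervals, hence in no $J$, hence not in $E$. Now let $\ell$ tend to infinity.
\end{proof}

\begin{lemma}\label{Lcount}
Let $Q\ge1$ and $\delta>0$.

{\rm(i)} There are $\ll1+Q\delta$ coprime pairs $(q,p)$ with $1\le q\le Q$ and $|q\alpha-p|\le\delta$.

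{\rm(ii)} There are $\ll M(Q)^{1/2}$ pairs $(q,p)\in\Z^2$ such that $q$ lies in a given interval of length $Q$ and $q\alpha-p$ lies in a given interval of length $2/Q$.
\end{lemma}

\begin{proof}
(i) Order the pairs by slope. Consecutive pairs form with the origin non-overlapping triangles of area at least $1/2$, inside a parallelogram of area $2Q\delta$.

(ii) Taking differences, it suffices to count the pairs with $|q|\le Q$ and $|q\alpha-p|\le2/Q$. There are $O(1)$ of them with $q=0$. The others are of the form $\pm k(q',p')$, with $O(1)$ possible coprime pairs $(q',p')$ by (i), and with $k^2\le2/(q'|q'\alpha-p'|)\le2M(Q)$.
\end{proof}

The next lemma disposes of the integers for which the large partial quotients of $\alpha$ matter.

\begin{lemma}\label{Lbdry}
For $K\ge1$ there is $\sigma_0(K)<1$, independent of $\alpha$, such that the following sets are $\sigma$-thin whenever $\sigma_0(K)\le\sigma<1$:

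{\rm(a)} the set $\R\setminus\Bad$;

{\rm(b)} the set of $\beta$ for which the infimum in \eqref{sim}, restricted to $q\|q\alpha\|\le f_\alpha(q)^K$, is zero;

{\rm(c)} the set of $\beta$ for which the infimum in \eqref{dual}, restricted to $|y|\le f_\alpha(\Pi)^K$, is zero.
\end{lemma}

\begin{proof}
Let $0<c<1/2$. In each case we cover the set by sets $E_n$ with $w_n(E_n)\ll c^\sigma$, the constant depending only on $K$ and $\sigma$.

(a) Let $E_n$ be the union of the intervals $|\beta-p/q|\le c/q^2$ with $2^n\le q^2<2^{n+1}$. Distinct centres are at least $2^{-n-1}$ apart, which gives the bound.

(b) Let $q\|q\alpha\|\le f_\alpha(q)^K$, and let $p$ be the integer nearest to $q\alpha$. Write $(q,p)=k(q',p')$ with $q',p'$ coprime, and put $D=\max\{1,q'|q'\alpha-p'|\}$. We have $q\|q\alpha\|=k^2q'|q'\alpha-p'|$. Using $f_\alpha(q)\ge M(q')$ if $D=1$, and $f_\alpha(q)\ge D^{1/K}$ if $D>1$, we get
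$$qf_\alpha(q)\|q\alpha\|\ge k^2D^{1+1/K}.$$
So, if the product in \eqref{sim} is less than $c$, then $\|kq'\beta\|<ck^{-2}D^{-1-1/K}$. Put these $\beta$ into $E_n$, where $2^n\le q'<2^{n+1}$. In a dyadic interval of level $n$ they are covered by $O(k)$ intervals of length $\ll c2^{-n}k^{-3}D^{-1-1/K}$. For given $n$, Lemma \ref{Lcount}(i) shows that $\ll2^j$ pairs $(q',p')$ have $2^j\le D<2^{j+1}$. Hence, for $\sigma$ close to $1$,
$$w_n(E_n)\ll c^\sigma\sum_{k\ge1}k^{1-3\sigma}\sum_{j\ge0}2^{j(1-\sigma-\sigma/K)}\ll c^\sigma .$$

(c) If $y=0$, the product in \eqref{dual} is at least $1$. So we may assume $1\le y\le f_\alpha(\Pi)^K$. Let $2^a\le\max\{1,|x|\}<2^{a+1}$ and $F=\max\{M(2^a),y^{1/K}\}$, so that $F\le f_\alpha(\Pi)$. If the product is less than $c$, then, for some integer $p$,
$$\Bigl|\beta-\frac{p-x\alpha}{y}\Bigr|<\frac{c}{2^ay^2F}.$$
Put this interval into $E_n$, where $2^n\le2^ay<2^{n+1}$. Note that $n$ and $y$ determine $a$. If the interval meets a given dyadic interval of level $n$, then $x\alpha-p$ lies in a given interval of length $\ll2^{-a}$. By Lemma \ref{Lcount}(ii), this happens for $\ll F^{1/2}$ pairs $(x,p)$. Hence, for $\sigma$ close to $1$,
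$$w_n(E_n)\ll c^\sigma\sum_{y\ge1}y^{-\sigma}F^{1/2-\sigma}\le c^\sigma\sum_{y\ge1}y^{-\sigma-(\sigma-1/2)/K}\ll c^\sigma .\qedhere$$
\end{proof}

We turn to lattices. Let $G=\SL_3(\R)$, and let $X$ be the space of unimodular lattices in $\R^3$, with invariant probability measure $m_X$. For $0<r\le1$, let $G_r$ be the set of $g\in G$ with $|g-1|\le r$ and $|g^{-1}-1|\le r$. Let $H\cong\SL_2(\R)$ be the subgroup acting on the first and third coordinates, and put $H_\lambda=\{h\in H:|h|^2\le\lambda\}$. This set is symmetric and has Haar measure $\asymp\lambda$ for $\lambda\ge2$. For row vectors $\xi,\zeta\in\R^2$, set
$$U(\xi)=\begin{pmatrix}1&0&0\\0&1&0\\ \xi_1&\xi_2&1\end{pmatrix},\qquad
V(\zeta)=\begin{pmatrix}1&0&0\\ \zeta_1&1&\zeta_2\\0&0&1\end{pmatrix},\qquad u(\beta)=U(\beta,0),$$
$$g_n=\diag(2^{-n/2},1,2^{n/2}),\qquad d_s=\diag(2^{-s/2},2^s,2^{-s/2}).$$
Then $g_n$ and $u(\beta)$ lie in $H$, we have $u(\theta)\in H_3$ for $|\theta|\le1$, and $d_s$ commutes with $H$. Moreover $g_nu(\beta)g_{-n}=u(2^n\beta)$ and, for $h=g_pu(\theta)$,
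\begin{equation}\label{conj}
(d_sh)V(\zeta)(d_sh)^{-1}=V(2^{3s/2}\zeta h^{-1}),\qquad
(d_sh)U(0,\xi_2)(d_sh)^{-1}=U(0,2^{(p-3s)/2}\xi_2).
\end{equation}
The first formula holds for every $h\in H$, viewed as a $2\times2$ matrix. Put
$$\Lambda_\beta=u(\beta)V(\alpha,0)\Z^3=\{(q,q\alpha+p,q\beta+r):q,p,r\in\Z\}.$$
To a dyadic interval $I=[b,b+2^{-n})$ we attach the lattice $\Lambda(I)=g_n\Lambda_b$. For $\beta\in I$ we have $g_n\Lambda_\beta=u(\theta)\Lambda(I)$ with $0\le\theta<1$. The lattices attached to the children of $I$ are $\omega_i\Lambda(I)$, where
$$\omega_i=g_\ell\,u(i/R)=u(i)\,g_\ell\qquad(0\le i<R).$$
A product of $k$ matrices $\omega_i$ has the form $g_{k\ell}u(\theta)$ with $0\le\theta<1$.

All the lattices $\Lambda(I)$ lie in
$$Y=\{hV(\xi)\Z^3:\ h\in H,\ \xi\in\R^2/\Z^2\}\cong(\SL_2(\R)\ltimes\R^2)/(\SL_2(\Z)\ltimes\Z^2).$$
The invariant probability measure $m_Y$ is obtained by taking $h$ uniformly in a fundamental domain for $H/\SL_2(\Z)$ and $\xi$ uniformly in $\R^2/\Z^2$. We regard $m_Y$ as an $H$-invariant measure on $X$. The letter $m$ stands for either $m_X$ or $m_Y$.

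Let $\mathcal A_\lambda\varphi(\Lambda)$ be the mean of $\varphi(h\Lambda)$ over $h\in H_\lambda$. We use the following well-known spectral gap estimate:
\begin{equation}\label{gap}
\Bigl\|\mathcal A_\lambda\varphi-\int\varphi\,dm\Bigr\|_{L^2(m)}\ll\lambda^{-2/5}\,\|\varphi\|_{L^2(m)}\qquad(\lambda\ge2).
\end{equation}
Indeed, a unitary representation of $\SL_2(\R)\ltimes\R^2$ without non-zero $\R^2$-invariant vectors is tempered on $\SL_2(\R)$ \cite[Chapter V, \S3.3]{HT}. By Moore's ergodicity theorem, this applies to the functions of mean zero on $X$. It also applies to the orthogonal complement of $L^2(\SL_2(\R)/\SL_2(\Z))$ in $L^2(Y)$. The functions of mean zero on $\SL_2(\R)/\SL_2(\Z)$ form a tempered representation too, because the modular surface has no eigenvalue in $(0,1/4)$; see \cite{Iw}. In a tempered representation, the matrix coefficients of $\mathrm{SO}(2)$-invariant unit vectors are $\ll|h|^{-1}\log(2|h|)$ \cite{CHH}. Since $H_\lambda$ is bi-invariant under $\mathrm{SO}(2)$, averaging this bound gives \eqref{gap}.

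For an open set $E\subset X$ and a bounded lower semicontinuous function $\varphi\ge0$ on $X$, put
$$E^+=H_3E,\qquad\varphi^+(\Lambda)=\sup_{h\in H_3}\varphi(h\Lambda),\qquad\cP\varphi(\Lambda)=\sum_{0\le i<R}\varphi(\omega_i\Lambda).$$
Let $\cT E$ be the open set of lattices $\Lambda$ such that $\omega_i\Lambda\in E$ for at least $R^{7/8}$ indices $i$.

\begin{lemma}\label{Lexp}
There is an absolute constant $\ell_0\ge2$ such that the following holds for $\ell\ge\ell_0$. If $m(E^+)\le2/R$ and $\varphi$ vanishes outside $E$, then
$$\|(\cP\varphi)^+\|_{L^2(m)}\le R^{5/8}\|\varphi^+\|_{L^2(m)}\qquad\text{and}\qquad m\bigl((\cT E)^+\bigr)\le R^{-1/2}\,m(E^+).$$
\end{lemma}

\begin{proof}
Let $h\in H_3$. We have $\varphi(\omega_ih\Lambda)\le\varphi^+(h'\Lambda)$ for every $h'\in H_3\omega_ih$. The sets $H_3\omega_ih$ lie in $H_{27R}$ and have the same Haar measure as $H_3$. They have bounded overlap, since $\omega_i\omega_j^{-1}=u(i-j)$. Hence $(\cP\varphi)^+\ll R\,\mathcal A_{27R}\varphi^+$. By \eqref{gap} and the Cauchy--Schwarz inequality,
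$$\|(\cP\varphi)^+\|_{L^2(m)}\ll R\bigl(R^{-2/5}+m(E^+)^{1/2}\bigr)\|\varphi^+\|_{L^2(m)}\ll R^{3/5}\|\varphi^+\|_{L^2(m)}.$$
As $3/5<5/8$, the first assertion follows. For the second, take $\varphi=1_E$, note that $(\cP\varphi)^+\ge R^{7/8}$ on $(\cT E)^+$, and apply Chebyshev's inequality.
\end{proof}

Let $\cC(\eta)$ be the open set of $\Lambda\in X$ such that $\Lambda$ or its dual contains a non-zero vector of length less than $\eta$.

\begin{lemma}\label{Lcusp}
For $0<\eta\le1$ and $s\ge0$ we have $m(d_{-s}\cC(\eta))\ll\eta^3+2^{-s}\eta^2$.
\end{lemma}

\begin{proof}
For $m_X$ this follows from Siegel's mean value formula. Now let $\Lambda=hV(\xi)\Z^3$. Up to the order of the coordinates, the vectors of $d_s\Lambda$ and of its dual are
$$\bigl(2^{-s/2}hw,\ 2^s(\xi w+k)\bigr)\quad\text{and}\quad\bigl(2^{s/2}\,{}^th^{-1}(w-k\,{}^t\xi),\ 2^{-s}k\bigr)\qquad(w\in\Z^2,\ k\in\Z).$$
A non-zero vector of the first kind with length less than $\eta$ has $w\ne0$. Integrating over $\xi$ and then using Siegel's formula in the plane, we see that the mean number of these vectors is $\ll(2^{-s}\eta)(2^s\eta^2)$. For the second kind, each $k$ contributes $\ll2^{-s}\eta^2$ to the mean number, and only the integers $|k|<2^s\eta$ occur.
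\end{proof}

The last two lemmas serve to compare the fibre over $\alpha$ with $m_Y$ and with $m_X$.

\begin{lemma}\label{LY}
Let $L\ge1$ and $n\ge0$ be integers, let $2^{-n/2}\le\rho\le1$, and assume that $M(2^L/\rho)\le2^L$. Let $W\subset X$ be open. Among the dyadic intervals $I\subset[0,1)$ of level $n$, the proportion of those with
\begin{equation}\label{thick}
V(\zeta)\Lambda(I)\in W\quad\text{whenever }|\zeta|\le\rho
\end{equation}
is $\ll2^{9L}m_Y(W^+)+2^{-2L}$.
\end{lemma}

\begin{proof}
Put $Z=2^L$ and $Q=2^{n/2}$. We may assume that $Z$ is large. For $I=[b_I,b_I+2^{-n})$, choose $\gamma_I\in\SL_2(\Z)\subset H$ such that $h_I=g_nu(b_I)\gamma_I$ has minimal norm. If $|h_I|>Z$, then the planar lattice $g_nu(b_I)\Z^2$ has a non-zero vector of length $\ll1/Z$. So there is $q$ with $1\le q\ll Q/Z$ and $\|q\beta\|\ll1/(QZ)$ for all $\beta\in I$. These intervals have total length $\ll Z^{-2}$. Let $\mathcal I$ be the set of the remaining intervals that satisfy \eqref{thick}.

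Let $I\in\mathcal I$, and let $(q_I,q_I')$ be the first row of $\gamma_I$. The first row of $h_I$ is $(q_I,q_I')/Q$, so $|q_I|,|q_I'|\le ZQ$. Also
$$\Lambda(I)=h_IV(\xi_I)\Z^3,\qquad\xi_I=(q_I\alpha,q_I'\alpha).$$
If $I,J\in\mathcal I$ give the same first row, then $h_Jh_I^{-1}=u(2^n(b_J-b_I+k))$ for some $k\in\Z$, and this matrix has norm at most $Z^2$. So each first row comes from $\ll Z^2$ intervals.

Let $\Omega_I\subset H_{3Z^2}\times\R^2/\Z^2$ be the set of $(h,\xi)$ with $h\in H_3h_I$ and $\xi$ within $\rho/Z$ of $\xi_I$. Its measure is $\gg\rho^2Z^{-2}$. By \eqref{conj} and \eqref{thick}, we have $hV(\xi)\Z^3\in W^+$ on $\Omega_I$.

Fix $\xi$. Cut $[-ZQ,ZQ]$ into $\ll Q\rho$ intervals of length at most $Z/\rho$. By Lemma \ref{Lcount}(ii), there are $\ll Q\rho Z^{1/2}$ integers $|q|\le ZQ$ with $\|q\alpha-\xi_1\|\le\rho/Z$, and likewise for $\xi_2$. So a point $(h,\xi)$ lies in $\ll Z^3Q^2\rho^2$ sets $\Omega_I$. Finally, the map $(h,\xi)\mapsto hV(\xi)\Z^3$ from $H_{3Z^2}\times\R^2/\Z^2$ to $Y$ has multiplicity at most $\#(\SL_2(\Z)\cap H_{9Z^4})\ll Z^4$. Therefore
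$$\#\mathcal I\cdot\rho^2Z^{-2}\ll Z^3Q^2\rho^2\cdot Z^4\,m_Y(W^+),$$
that is, $\#\mathcal I\ll2^nZ^9m_Y(W^+)$.
\end{proof}

Put $a_\tau=\diag(2^{-\tau/2},2^{-\tau/2},2^\tau)$. The action of $a_\tau$ on $X$ is exponentially mixing \cite[\S2.4]{KM}: there is $\kappa>0$ such that, for $\tau\ge0$ and smooth $\varphi,\psi$,
\begin{equation}\label{mix}
\Bigl|\int\varphi(a_\tau\Lambda)\psi(\Lambda)\,dm_X-\int\varphi\,dm_X\int\psi\,dm_X\Bigr|\ll2^{-\kappa\tau}\,\mathrm S(\varphi)\,\mathrm S(\psi),
\end{equation}
where $\mathrm S$ is an $L^2$ Sobolev norm of fixed order. The next lemma follows by Margulis's thickening argument.

\begin{lemma}\label{LX}
There is an absolute constant $C>0$ such that, for $\tau\ge0$, $0<r\le1$ and every open set $W\subset X$,
$$\mes\{\xi\in[0,1]^2:\ a_\tau U(\xi)\Z^3\in W\}\ll m_X(G_rW)+r^{-C}2^{-\kappa\tau}.$$
\end{lemma}

\begin{proof}
Let $\Xi$ be the set on the left. Convolving the indicator function of $G_{r/5}W$ with a bump function supported in $G_{r/25}$, we get a smooth $\varphi$ with values in $[0,1]$, equal to $1$ on $G_{r/25}W$ and to $0$ outside $G_rW$, and with $\mathrm S(\varphi)\ll r^{-O(1)}$.

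Let $P_r$ be the set of $g\in G_{r/25}$ with $g_{31}=g_{32}=0$. It is a neighbourhood of the identity in a six-dimensional subgroup, and $a_\tau P_ra_{-\tau}\subset P_r$. Hence $\varphi(a_\tau g\Z^3)=1$ for all $g$ in $P_rU(\Xi)$, a set of Haar measure $\gg r^6\mes\Xi$. Choose a smooth non-negative function on $G$, supported in a fixed compact set, at least $1$ on $P_rU([0,1]^2)$, with integral $\ll r^6$ and derivatives $\ll r^{-O(1)}$. Let $\psi$ be its periodization on $X$. By \eqref{mix},
$$r^6\mes\Xi\ll\int\varphi(a_\tau\Lambda)\psi(\Lambda)\,dm_X\ll r^6m_X(G_rW)+r^{-O(1)}2^{-\kappa\tau}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{T2}}

With $\kappa$ and $C$ as in Lemma \ref{LX}, fix an integer $A\ge100$ such that
\begin{equation}\label{A}
\kappa(A/2-25)\ge54C+25 .
\end{equation}
Put $K=2(A+1)$, and fix $\sigma<1$ with $\sigma\ge\sigma_0(K)$ and $\sigma\ge1-1/(10A)$. All these constants are absolute. Let $c>0$ be smaller than a suitable absolute constant. By periodicity, we only consider $\beta\in[0,1)$.

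A \emph{square} is a set
$$\cQ=\{(s,n)\in\Z^2:\ S\le s<S+L,\ N\le n<N+L\},$$
where $L$ is a power of $2$, the integers $S\ge0$ and $N$ are multiples of $L$, and $AL\le N-S\le3AL$. We put $T=(N-S)/2$, and call $\cQ$ \emph{admissible} if
\begin{equation}\label{adm}
2^L\ge N/c\qquad\text{and}\qquad2^L\ge M(2^{S+T-L}).
\end{equation}
With $\eta=(c/N)^{1/3}$, let $F(\cQ)$ be the set of $\beta\in[0,1)$ such that $d_sg_n\Lambda_\beta\in\cC(\eta)$ for some $(s,n)\in\cQ$. Let $F^{(c)}$ be the union of the sets $F(\cQ)$ over all admissible squares. In Steps 1 to 3 we show that $\bigcap_cF^{(c)}$ is $\sigma$-thin. In Step 4 we deduce the theorem.

\medskip\noindent\textbf{Step 1. Dangerous intervals.}
Fix an admissible square. Let $\ell$ be the largest power of $2$ with $2^{7\ell}\le N/(cL)$, and put $R=2^\ell$. Thus
\begin{equation}\label{R}
R^7\le N/(cL)<R^{14}.
\end{equation}
By \eqref{adm} we have $\ell\le L$, so $\ell$ divides $L$. Since $c$ is small, $\ell$ and $L$ are large. Put
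$$P=20L\quad\text{if }T\ge S+23L,\qquad P=50L\quad\text{otherwise},$$
and $j=P/\ell$, $k=L/\ell$. For $\mu\in\{1,2,4\}$, let
$$E_\mu=\bigcup_{S\le s<S+L}d_{-s}\,\cC(\mu R\eta),$$
where $s$ runs through integers. The set $E_\mu^+$ lies in the same union with $8R\eta$ in place of $\mu R\eta$. By \eqref{R} we have $L\eta^3\le R^{-7}$, and Lemma \ref{Lcusp} gives
$$m(E_\mu^+)\ll LR^3\eta^3+R^2\eta^2\ll R^{-2}.$$
So $m(E_\mu^+)\le1/R$. Define open sets $D_\mu^{(i)}$ by downward induction:
$$D_\mu^{(k)}=\emptyset,\qquad D_\mu^{(i)}=E_\mu\cup\cT D_\mu^{(i+1)}\quad(0\le i<k),\qquad D_\mu^{(i)}=\cT D_\mu^{(i+1)}\quad(-j\le i<0).$$
Lemma \ref{Lexp} shows inductively that $m\bigl((D_\mu^{(i)})^+\bigr)\le1/R+2R^{-3/2}\le2/R$ for $i\ge0$. Applying it $j$ more times, we find that $D_\mu:=D_\mu^{(-j)}$ satisfies
\begin{equation}\label{small}
m(D_\mu^+)\le R^{-j/2}=2^{-P/2}.
\end{equation}

Whether $\Lambda$ lies in $D_\mu$ depends, in a monotone way, on finitely many conditions of the form $d_sg_pu(\theta)\Lambda\in\cC(\mu R\eta)$, with $S\le s<S+L$, $P\le p<P+L$ and $0\le\theta<1$. Elements of $G_1$ map $\cC(\mu R\eta)$ into $\cC(2\mu R\eta)$. Hence, for $\mu\in\{1,2\}$ and $g\in G$,
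\begin{equation}\label{stab}
gD_\mu\subset D_{2\mu}\quad\text{if}\quad\bigl(d_sg_pu(\theta)\bigr)\,g\,\bigl(d_sg_pu(\theta)\bigr)^{-1}\in G_1\ \text{ for all such }s,p,\theta .
\end{equation}

Call a dyadic interval $I\subset[0,1)$ of level $N+i\ell$, where $-j\le i\le k$, \emph{dangerous} if $\Lambda(I)\in D_1^{(i)}$. For $i<k$, an interval which is not dangerous has fewer than $R^{7/8}$ dangerous children.

Every $\beta\in F(\cQ)$ lies in a dangerous interval. Indeed, let $d_sg_n\Lambda_\beta\in\cC(\eta)$ with $(s,n)\in\cQ$. Write $n=N+i\ell+p$ with $0\le i<k$ and $0\le p<\ell$, and let $I\ni\beta$ have level $N+i\ell$. Then $d_sg_n\Lambda_\beta=g_pu(\theta)d_s\Lambda(I)$ and $|g_pu(\theta)|\le R$. So $\Lambda(I)\in E_1\subset D_1^{(i)}$.

Let $F_*$ be the union of the dangerous intervals of level $N-P$. For $-j\le i<k$, let $F_i$ be the union of the dangerous children of the non-dangerous intervals of level $N+i\ell$. Considering the longest dangerous interval that contains a given point, we see that
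\begin{equation}\label{cover}
F(\cQ)\subset F_*\cup\bigcup_{-j\le i<k}F_i .
\end{equation}
Moreover, by \eqref{R} and since $\sigma\ge15/16$,
\begin{equation}\label{wi}
w_{N+i\ell}(F_i)\le R^{7/8-\sigma}\le(cL/N)^{1/224}.
\end{equation}

\medskip\noindent\textbf{Step 2. The set $F_*$.}
Put $n_*=\max\{0,S-T\}$. This is an integer, and $0\le N-P-n_*\le3T\le5AL$. We claim that
\begin{equation}\label{claim}
\mes(F_*\cap J)\ll2^{-L}|J|\quad\text{for every dyadic interval $J\subset[0,1)$ of level }n_* .
\end{equation}

\emph{First case: $T\ge S+23L$.} Here $P=20L$ and $n_*=0$. Put $\rho=2^{-3S/2-13L}$. For $s,p,\theta$ as in \eqref{stab},
$$2^{3s/2}\,|g_pu(\theta)|\,\rho\le\sqrt3\cdot2^{3S/2+12L}\rho\le1 .$$
By \eqref{conj} and \eqref{stab}, we get $V(\zeta)D_1\subset D_2$ for $|\zeta|\le\rho$. We have $(N-P)/2=S/2+T-10L\ge3S/2+13L$, so $\rho\ge2^{-(N-P)/2}$. Also $2^L/\rho\le2^{S+T-L}$, so $M(2^L/\rho)\le2^L$ by \eqref{adm}. Lemma \ref{LY}, with $n=N-P$ and $W=D_2$, together with \eqref{small}, now gives
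$$\mes F_*\ll2^{9L}\,2^{-10L}+2^{-2L}\ll2^{-L}.$$

\emph{Second case: $T<S+23L$.} Here $P=50L$. Put $\tau=T-25L$ and $Q=2^{S+\tau/2}$, and consider the planar unimodular lattice and its dual,
$$\Delta=\{(q/Q,\ Q(q\alpha+p)):q,p\in\Z\},\qquad\Delta^*=\{(Q(q\alpha+p),\ -q/Q):q,p\in\Z\}.$$
Since $d_Sg_{N-P}=a_\tau\diag(1/Q,Q,1)$, we have
\begin{equation}\label{horo}
d_Sg_{N-P}\Lambda_\beta=a_\tau U(Q\beta,0)(\Delta\times\Z).
\end{equation}
The lattice $U(\xi)(\Delta\times\Z)$ depends only on $\xi$ modulo $\Delta^*$. Let
$$\Xi=\{\xi\in\R^2/\Delta^*:\ a_\tau U(\xi)(\Delta\times\Z)\in d_SD_2^+\}.$$

We first bound $\mes\Xi$. A non-zero vector of $\Delta$ of length less than $1$ has $1\le|q|\le Q$, so its squared length is at least $1/M(Q)$. By \eqref{adm}, this is at least $2^{-L}$. Hence $\Delta=B\Z^2$ for some $B\in\SL_2(\R)$ with $|B|^2\ll2^L$. Place $B$ in the upper left corner of $G$. Then $B$ commutes with $a_\tau$, and
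$$a_\tau U(\xi)(\Delta\times\Z)=B\,a_\tau U(\xi B)\Z^3 .$$
We apply Lemma \ref{LX} with $W=B^{-1}d_SD_2^+$ and $r=2^{-54L}$. Moving an element of $G_r$ past $B^{-1}$ and past an element of $H_3$, we see that
$$G_rW\subset B^{-1}d_SH_3\,(d_{-S}G_{r'}d_S)\,D_2\qquad\text{with }r'\ll2^{-53L}.$$
For $s,p,\theta$ as in \eqref{stab}, conjugation by $d_{s-S}\,g_pu(\theta)$ multiplies norms by at most $3\cdot2^{3L/2+P+L}=3\cdot2^{105L/2}$. As $L$ is large, \eqref{stab} applies to every $g\in d_{-S}G_{r'}d_S$. Thus $G_rW\subset B^{-1}d_SD_4^+$. Since $m_X$ is $G$-invariant and $\tau\ge(A/2-25)L$, we deduce from \eqref{small} and \eqref{A} that
\begin{equation}\label{Xi}
\mes\Xi\ll2^{-25L}+2^{54CL-\kappa\tau}\ll2^{-25L}.
\end{equation}

Next, put $\rho=2^{-(3\tau+P+L)/2}$, so that $Q\rho=2^{S-T-L/2}$. Let $\beta$ lie in a dangerous interval $I$ of level $N-P$, and let $0\le\xi_2\le\rho$. By \eqref{horo}, for some $\theta\in[0,1)$,
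$$a_\tau U(Q\beta,\xi_2)(\Delta\times\Z)=d_S\,u(\theta)\,g\,\Lambda(I),\qquad g=U(0,2^{3(S+\tau)/2}\xi_2).$$
By \eqref{conj} and the choice of $\rho$, \eqref{stab} applies to $g$. So $g\Lambda(I)\in D_2$, and $(Q\beta,\xi_2)$ projects into $\Xi$.

The multiplicity of the projection of the rectangle $QJ\times[0,\rho]$ to $\R^2/\Delta^*$ is at most the number of pairs $(q,p)$ with $|q\alpha+p|\le2^{-n_*}$ and $|q|\le Q\rho$. As $Q\rho\le2^{n_*}$, Lemma \ref{Lcount}(ii) and \eqref{adm} bound this number by $O(M(2^{n_*})^{1/2})=O(2^{L/2})$. With \eqref{Xi} we obtain
$$Q\rho\cdot\mes(F_*\cap J)\ll2^{L/2-25L}.$$
On the other hand, $Q\rho|J|=2^{S-T-n_*-L/2}\ge2^{-23L-L/2}$. This proves \eqref{claim}.

The set $F_*$ is a union of dyadic intervals of level $N-P$. So \eqref{claim} and the choice of $\sigma$ yield
\begin{equation}\label{wstar}
w_{n_*}(F_*)\ll2^{-L}\,2^{(1-\sigma)(N-P-n_*)}\le2^{-L/2}.
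\end{equation}

\medskip\noindent\textbf{Step 3. Summation over the squares.}
Let $\mathcal E_n$ be the union, over all admissible squares, of the sets $F_i$ with $N+i\ell=n$ and of the sets $F_*$ with $n_*=n$. By \eqref{cover}, the sets $\mathcal E_n$ cover $F^{(c)}$.

A square contributes at most one set $F_i$ to $\mathcal E_n$, and only if $N-50L\le n<N+L$. Since $N\ge100L$, this forces $N\asymp n$ and $L\le n$. It leaves $O(1)$ squares for each $L$. A square contributes $F_*$ only if $n\le S\le n+3AL/2$, which again leaves $O(1)$ squares for each $L$. By \eqref{wi}, \eqref{wstar} and \eqref{adm}, with $L$ running through the powers of $2$,
$$w_n(\mathcal E_n)\ll\sum_{L\le n}(cL/n)^{1/224}+\sum_{2^L\ge1/c}2^{-L/2}\ll c^{1/224}.$$
Hence $\bigcap_cF^{(c)}$ is $\sigma$-thin.

\medskip\noindent\textbf{Step 4. Conclusion.}
Let $\beta\in[0,1)$ lie neither in $\Q+\Q\alpha$ nor in any of the three sets of Lemma \ref{Lbdry}. Assume that \eqref{sim} or \eqref{dual} fails. It is enough to prove that $\beta\in F^{(c)}$ for every small $c$.

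In the case of \eqref{sim}, write $\Pi=q$. In both cases put
$$\eta_0=\Bigl(\frac{c}{1000\log\Pi}\Bigr)^{1/3}.$$
None of the products in \eqref{sim} and \eqref{dual} vanishes. So, with $\Pi$ as large as we wish in terms of $c$ and $\beta$, we are in one of the following two situations.

(a) We have $q\|q\alpha\|\|q\beta\|<\eta_0^3$ and $q\|q\alpha\|>f_\alpha(q)^K$. Define real numbers $s,t$ by $2^s=\eta_0/\|q\alpha\|$ and $2^t=q\|q\alpha\|/\eta_0^2$. Since $\beta\in\Bad$, we have $\|q\alpha\|\ll_\beta\eta_0^3$, so $s\ge0$ for large $q$. The lattice $\diag(2^{-s-t},2^s,2^t)\Lambda_\beta$ has a non-zero vector whose coordinates are at most $\eta_0$ in absolute value.

(b) We have $\Pi\|x\alpha+y\beta\|<\eta_0^3$ and $|y|>f_\alpha(\Pi)^K$. Define $s,t$ by $2^s=\max\{1,|x|\}/\eta_0$ and $2^t=|y|/\eta_0$. The dual of $\Lambda_\beta$ contains the vectors $(x\alpha+y\beta+p,-x,-y)$ with $p\in\Z$. So the dual of $\diag(2^{-s-t},2^s,2^t)\Lambda_\beta$ has a non-zero vector whose coordinates are at most $\eta_0$ in absolute value.

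In both situations,
$$s\ge0,\qquad2^t\ge f_\alpha(\Pi)^K,\qquad2^{s+t}\le\Pi\eta_0^{-2},\qquad d_sg_{s+2t}\Lambda_\beta\in\cC(2\eta_0).$$
Put $s'=\lfloor s\rfloor$ and $n'=\lfloor s+2t\rfloor$. Then $d_{s'}g_{n'}\Lambda_\beta\in\cC(4\eta_0)$. Let $L$ be the power of $2$ with $(A+1)L\le n'-s'<2(A+1)L$, and put $S=L\lfloor s'/L\rfloor$ and $N=L\lfloor n'/L\rfloor$. Then $AL\le N-S\le3AL$, so these numbers define a square $\cQ$ containing $(s',n')$.

We have $2t<n'-s'+1\le KL$, whence $2^L\ge f_\alpha(\Pi)^2\ge(\log\Pi)^2$. For large $\Pi$ we also have
$$N\le2(s+t)\le4\log\Pi,\qquad2^{S+T-L}\le2^{s+t-L}\le\Pi\eta_0^{-2}(\log\Pi)^{-2}\le\Pi .$$
It follows that $N/c\le2^L$ and $M(2^{S+T-L})\le f_\alpha(\Pi)\le2^L$, so $\cQ$ is admissible. Finally $(4\eta_0)^3\le c/N$. Thus $\beta\in F(\cQ)$, and Theorem \ref{T2} is proved. \qed

\section{Proofs of Theorem \ref{T1} and of the corollaries}

If \eqref{c1} fails, then $\Mad_\alpha(f)$ is empty, because $\|q\beta\|\le1/2$. Assume from now on that \eqref{c1} holds. Then $\alpha$ is irrational and, $f$ being non-decreasing, $M(q)\ll_{\alpha,f}f(q)$. If \eqref{c2} holds as well, then $f_\alpha\ll_{\alpha,f}f$, and $\Mad_\alpha(f)$ has full dimension by Theorem \ref{T2} and Lemma \ref{Lthin}.

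Suppose that \eqref{c2} fails. It is enough to bound, for $0<c\le f(1)$, the dimension of the set $\mathcal M$ of $\beta\in[0,1)$ with $qf(q)\|q\alpha\|\|q\beta\|\ge c$ for all $q\ge1$. Fix an integer $\ell\ge\ell_0$ and put $R=2^\ell$. Let $Q$ tend to infinity through a sequence of integers along which $f(Q)/\log Q\to0$. Let $L$ be the largest multiple of $\ell$ with $2^{24L}\le Q$, and put $\eta=(c/f(Q))^{1/3}\le1$. Then $\eta^3L\to\infty$.

For $\delta>0$, let $\cB(\delta)$ be the open set of $\Lambda\in X$ such that, for every real $s\in[0,L]$, all non-zero vectors of $d_s\Lambda$ are longer than $\delta$. Let $\beta\in\mathcal M$, $0\le s\le L$ and $L\le n\le46L$. A non-zero vector of $d_sg_n\Lambda_\beta$ of length less than $\eta$ would have $1\le|q|\le2^{(s+n)/2}\le Q$. The product of its coordinates would then be at least $c/f(Q)=\eta^3$ in absolute value, which is impossible. Consequently,
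\begin{equation}\label{surv}
\Lambda(I)\in\cB(\eta/2)\quad\text{if $I$ meets $\mathcal M$ and has level between $L$ and $46L$.}
\end{equation}

We claim that $m_Y(\cB(\eta/8))\to0$. Fix $h\in H$. For each primitive $w\in\Z^2$, taken up to sign, with $1\le|hw|\le2^{L/2}\eta/16$, consider the event
$$\|\xi w\|\le(\eta/16)^3\,|hw|^{-2}$$
in $\xi\in\R^2/\Z^2$. If it occurs, then $hV(\xi)\Z^3\notin\cB(\eta/8)$, as we see by choosing $s$ with $2^{-s/2}|hw|=\eta/16$. These events are pairwise independent, since no two of the vectors $w$ are proportional. The sum of their probabilities is $\gg_h\eta^3L$ for large $Q$. By Chebyshev's inequality, the probability that none of them occurs tends to $0$. The claim follows by dominated convergence.

Put $\cB=\cB(\eta/4)$. As $\cB^+\subset\cB(\eta/8)$, we have $m_Y(\cB^+)\le1/R$ for large $Q$. Let $k=20L/\ell$, and define $\varphi_0=1_\cB$ and $\varphi_{i+1}=1_\cB\cdot\cP\varphi_i$. Thus $\varphi_k(\Lambda)$ counts the sequences of $k$ steps $\omega_i$ which, starting from $\Lambda$, stay in $\cB$. Lemma \ref{Lexp} gives $\|\varphi_k^+\|_{L^2(m_Y)}\le R^{5k/8}$. So the open set $W=\{\varphi_k>R^{7k/8}\}$ satisfies
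$$m_Y(W^+)\le R^{-k/2}=2^{-10L}.$$

Call a dyadic interval $I\subset[0,1)$ of level $26L$ rich if more than $R^{7k/8}$ of its subintervals of level $46L$ meet $\mathcal M$. Let $\rho=2^{-13L}$ and $|\zeta|\le\rho$. By \eqref{conj}, the conjugate of $V(\zeta)$ by $d_sg_pu(\theta)$ lies in $G_1$ whenever $0\le s\le L$, $0\le p\le20L$ and $0\le\theta<1$. So \eqref{surv} shows that $V(\zeta)\Lambda(I)\in W$ for every rich $I$. Moreover $M(2^L/\rho)\le M(Q)\le2^L$ for large $Q$, since $M(Q)\ll_{\alpha,f}f(Q)=o(L)$. By Lemma \ref{LY}, the proportion of rich intervals is $\ll2^{-L}$. The number of intervals of level $46L$ that meet $\mathcal M$ is therefore
$$\ll2^{26L}\bigl(2^{-L}\cdot2^{20L}+2^{35L/2}\bigr)\ll2^{45L}.$$
This holds for arbitrarily large $L$, so $\dim\mathcal M\le45/46$. Theorem \ref{T1} is proved. \qed

\medskip
Corollary \ref{C1} is Theorem \ref{T1} for $f(q)=(\log2q)^\lambda$. Corollary \ref{C2} follows from Theorem \ref{T2} and Lemma \ref{Lthin}, because $\sigma$ does not depend on $\alpha$ and countable unions of $\sigma$-thin sets are $\sigma$-thin. For $\alpha\in\Bad$ we have $f_\alpha(q)\ll_\alpha\log2q$. So the set in Corollary \ref{C3} meets every vertical line over $\Bad$ in a set of dimension $1$. Since $\dim\Bad=1$, it has dimension $2$ by \cite[Corollary 7.12]{Fa}. \qed

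\section{Further results}

Taking for $\mathcal S$ the set of real quadratic irrationals in Corollary \ref{C2}, we get a set of full dimension of numbers $\beta\in\Bad$ such that
\begin{equation}\label{mad}
\liminf_{q\to+\infty}\,q\cdot\log q\cdot\|q\alpha\|\cdot\|q\beta\|>0
\end{equation}
for all real quadratic irrationals $\alpha$ at once. Here is another consequence of the intersection property.

\begin{corollary}
There is an uncountable subset of $\Bad$ any two distinct elements $\alpha,\beta$ of which satisfy \eqref{mad}.
\end{corollary}

\begin{proof}
By Zorn's lemma there is a maximal subset of $\Bad$ whose distinct elements satisfy \eqref{mad} in pairs. If it were countable, Corollary \ref{C2} would allow us to enlarge it.
\end{proof}

We end with what is not proved here. The bound $45/46$ in Theorem \ref{T1} has not been optimized, and one expects $\Mad_\alpha(f)$ to be empty when $f(q)=o(\log q)$. This would contain the Littlewood conjecture, and our method does not reach it. Also, the constant $\sigma$ in Theorem \ref{T2} is close to $1$, and we do not know whether $\Mad_\alpha(f_\alpha)$ is winning for Schmidt's game.

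\end{document}
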